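\documentclass{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\Part}{\mathcal{P}}
\newcommand{\Tree}{\mathcal{T}}

\begin{document}

\title[Two-generator alternating knots]
{Classification of alternating knots with two-generator groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{alternating knot; tunnel number; generating pair; double branched covering.}
\subjclass[2020]{Primary 57K10, Secondary 57K32, 57M12}

\begin{abstract}
We prove the two-generator conjecture for alternating knots: the group of a non-trivial alternating knot is generated by two elements if and only if the knot has tunnel number one. This gives a complete list of such knots. As a further application of the method, we prove Reid's conjecture on conjugate generators for all hyperbolic knots.
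\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

In \cite[Theorem 1]{Lackenby}, Lackenby classified the alternating knots of tunnel number one, together with their unknotting tunnels. The group of a tunnel number one knot is generated by two elements. The converse is the following conjecture, usually attributed to Scharlemann. It is the proposed answer to Moser's problem of characterising geometrically the knots with two-generator groups (see \cite[Section 1]{Bleiler-Jones} for its history).

\begin{conjecture}
\label{conj}
A non-trivial knot in $S^3$ whose group is generated by two elements has tunnel number one.
\end{conjecture}

Norwood \cite{Norwood} showed that such a knot is prime. The conjecture was proved for cable knots by Bleiler \cite{Bleiler} and for Montesinos knots by Klimenko and Sakuma \cite{Klimenko-Sakuma}. Satellite knots were studied by Bleiler and Jones \cite{Bleiler-Jones} and by Boileau and Weidmann \cite{Boileau-Weidmann}. When both generators are meridians, the knot is a $2$-bridge knot by Boileau and Zimmermann \cite{Boileau-Zimmermann}. On the other hand, a closed $3$-manifold of rank two can have Heegaard genus three \cite{Boileau-Zieschang}, and rank and genus can differ for hyperbolic $3$-manifolds \cite{Li}.

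The purpose of this paper is to settle Conjecture \ref{conj} for all alternating knots, with no assumption on the generators.

\begin{theorem}
\label{main-theorem}
For a non-trivial alternating knot $K$, the following conditions are equivalent.
\begin{enumerate}
\item The knot group $G(K)$ is generated by two elements.
\item $K$ has tunnel number one.
\item $K$ is a $2$-bridge knot, or a Montesinos knot with three rational tangles, of slopes $\beta_1/2$, $\beta_2/\alpha_2$ and $\beta_3/\alpha_3$, where $\alpha_2$ and $\alpha_3$ are odd.
\end{enumerate}
\end{theorem}

The equivalence of (2) and (3) is due to Lackenby. His argument starts from a Heegaard surface, which is not available under (1). We prove directly that (1) implies (3), and so we also recover his list of knots, though not his list of tunnels. Since the rank of a knot group exceeds the tunnel number by at most one, we obtain the following.

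\begin{corollary}
If an alternating knot has tunnel number $n\le 2$, then its group has rank exactly $n+1$. In particular, this holds for all alternating $3$-bridge knots.
\end{corollary}

Our second result concerns Reid's conjecture (see \cite{Callahan}), which says that two conjugate elements can generate a knot group only if they are peripheral. Callahan \cite{Callahan} proved this for the figure-eight knot and the trefoil.

\begin{theorem}
\label{thm:Reid}
If the group of a hyperbolic knot $K$ is generated by two conjugate elements, then they are parabolic. Consequently, $K$ is a $2$-bridge knot, and the two elements form its upper or lower meridian pair, up to inversions and simultaneous conjugation.
\end{theorem}

We do not treat Conjecture \ref{conj} for non-alternating knots, nor Reid's conjecture for non-hyperbolic knots.

\medskip

Our proofs are based on the idea by which Aimi, Lee, Sakai and Sakuma \cite{ALSS}, following a suggestion of Boileau, gave a proof of Agol's classification of the parabolic generating pairs of $2$-bridge link groups. A generating pair is inverted by an elliptic element of order $2$, and the resulting symmetry is tested against the classes $\omega$ that tunnels define in the homology of the double branched covering. In \cite{ALSS} the link is given, and the test excludes pairs. Here we use it to exclude knots.

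The inverting element of any generating pair acts as $\pm1$ on this homology (Proposition \ref{prop:involution}). The classes $\omega$ of the crossing arcs of an alternating diagram distinguish its twists (Lemma \ref{lem:omega}). By the flyping theorem, these two facts force the diagram to be algebraic. The double branched covering is then a graph manifold on which the symmetry is a half-turn along the fibres, and a study of the quotient space leaves only the knots in (3).

The inverting element goes back to J{\o}rgensen \cite{Jorgensen}, and its use to control quotient spaces may be compared with \cite{Boileau-Weidmann}. Lemma \ref{lem:omega} is a knot-theoretic form of known facts on the Jacobian of a graph \cite{BHN, Baker-Norine}. For other applications of the flyping theorem to symmetries, see \cite{Boyle, Costa-QH}.

\medskip

Section \ref{sec:description} fixes the notation and reduces Theorem \ref{main-theorem} to the hyperbolic case. In Section \ref{sec:inverting}, we construct an involution of the double branched covering from a generating pair. In Section \ref{sec:crossing}, we compute the classes of the crossing arcs. Non-algebraic diagrams are excluded in Section \ref{sec:polyhedral}, and algebraic diagrams are treated in Section \ref{sec:algebraic}, where the proof of Theorem \ref{main-theorem} is completed. Theorem \ref{thm:Reid} is proved in Section \ref{sec:application}.

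\section{Precise description of Theorem \ref{main-theorem}}
\label{sec:description}

For a knot $K$ in $S^3$, let $E(K)$ be its exterior, $M(K)$ the double branched covering, and $t$ the covering involution. The group $H_1(M(K))$ is finite of odd order, and $t$ acts on it as $-1$. A \emph{Montesinos knot} is obtained by inserting $k\ge3$ rational tangles, of slopes $\beta_i/\alpha_i$ with $\alpha_i\ge 2$, into a twisted band. In this case $M(K)$ is Seifert fibred over $S^2(\alpha_1,\dots,\alpha_k)$.

The knots in Theorem \ref{main-theorem}(3) have tunnel number one \cite[Theorem 2.2]{MSY}, and (2) clearly implies (1). A two-generator knot is prime \cite{Norwood}, and a prime alternating knot is either hyperbolic or a $(2,n)$-torus knot \cite{Menasco}. The latter is a $2$-bridge knot. \emph{So it remains to show that a hyperbolic alternating knot with a two-generator group satisfies condition (3).}

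A \emph{tunnel} for $K$ is an arc $\tau$ with $\tau\cap K=\partial\tau$. Its inverse image in $M(K)$ is a circle, and we write
\[
\omega(\tau)\in H_1(M(K))/\{\pm1\}
\]
for the class of this circle. It is unchanged by isotopies that slide $\partial\tau$ along $K$. This is the invariant of \cite[Section 5]{ALSS}: if $\{m_1,m_2\}$ is the meridian pair determined by $\tau$, then $\omega(\tau)$ is the image of $m_1m_2$ under the natural epimorphism
\begin{equation}
\label{eq:dihedral}
G(K)\longrightarrow H_1(M(K))\rtimes\ZZ_2 .
\end{equation}
A homeomorphism $f\colon(S^3,K)\to(S^3,K')$ has two lifts to the double branched coverings. It induces an isomorphism $f_*$ of their first homology groups, which is defined up to sign and depends only on the pairwise isotopy class of $f$. We have $f_*\omega(\tau)=\omega(f(\tau))$.

A prime alternating knot has a reduced prime alternating diagram $D$. We regard $D$ as a $4$-valent graph in $S^2$ and call its edges \emph{segments}. The crossings of $D$ are identified with the edges of the Tait graph $\Gamma$, whose vertices are the black regions of a checkerboard colouring, and also with the edges of the dual graph $\Gamma^*$. Both graphs are $2$-connected and have no loops or bridges. For a crossing $c$, we write $\omega(c)$ for the class of the vertical \emph{crossing arc} that joins the two strands at $c$. Two distinct crossings are \emph{twist equivalent} if they are parallel edges of $\Gamma$ or of $\Gamma^*$.

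For a set $X$ of crossings, let $X^c$ be its complement and $d(X)$ the number of segments joining $X$ to $X^c$. Since $D$ is connected and prime,
\begin{equation}
\label{eq:prime}
d(X)\ge 4 \quad\text{whenever $X$ and $X^c$ are non-empty.}
\end{equation}
Following Conway, we call $D$ \emph{algebraic} if it can be reduced to a graph with two vertices by repeatedly collapsing a bigon to a vertex.

\section{Inverting elliptic elements for arbitrary generating pairs}
\label{sec:inverting}

Let $K$ be a hyperbolic knot, regard $G=G(K)$ as a Kleinian group, and let $\xi\colon G\to\ZZ$ be the abelianisation. Suppose $G=\langle a,b\rangle$. Then $a$ and $b$ have no common fixed point at infinity. Let $\eta$ be the common perpendicular to their axes, where the axis of a parabolic element means its fixed point. The $\pi$-rotation $h$ about $\eta$ satisfies
\[
hah=a^{-1},\qquad hbh=b^{-1}.
\]
As in \cite{ALSS}, we call $h$ the \emph{inverting elliptic element} of the pair.

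\begin{lemma}
\label{lem:inversion}
The element $h$ induces a strong inversion $\bar h$ of $K$. In particular, $\bar h$ preserves the orientation of $S^3$, reverses that of $K$, and $\Fix(\bar h)-K$ consists of two open arcs.
\end{lemma}

\begin{proof}
The element $h$ normalises $G$, and $h\notin G$ because $G$ is torsion free. So it induces an orientation-preserving involution of $S^3-K$, which acts as $-1$ on $H_1(E(K))$. The induced automorphism of $H_1(\partial E(K))$ has finite order, determinant $1$ and an eigenvalue $-1$, and hence equals $-1$. Thus the involution is hyperelliptic on the cusp torus, and it extends to an involution of $(S^3,K)$ reversing $K$. By Smith theory its fixed point set is a circle, which meets $K$ in two points.
\end{proof}

The next proposition contains all that we shall use about the generators in the proof of Theorem \ref{main-theorem}.

\begin{proposition}
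\label{prop:involution}
Let $K$ be a hyperbolic knot whose group is generated by two elements. Then some strong inversion of $K$ lifts to an orientation-preserving involution $s$ of $M(K)$ with the following properties.
\begin{enumerate}
\item $s$ acts as the identity on $H_1(M(K))$.
\item $\Fix(s)$ is a circle.
\item The closed $3$-manifold $M(K)/s$ has cyclic fundamental group.
\end{enumerate}
\end{proposition}

\begin{proof}
After Nielsen transformations, we may assume that $\xi(a)=1$ and $\xi(b)=0$. Put $G_0=\xi^{-1}(2\ZZ)$, $N=\langle G,h\rangle$ and $u=ha$, so that $u^2=1$. The manifold $\HH^3/G_0$ is the complement in $M(K)$ of the lift of $K$. The action of $N/G_0\cong(\ZZ_2)^2$ on it extends to $M(K)$, and $a$ induces $t$. Let $s$ be the involution induced by $u$. It is a lift of $\bar h$.

(1) The group $G_0$ is generated by $b$, $aba^{-1}$ and $a^2$. In $H_1(M(K))$ we have $[aba^{-1}]=t_*[b]=-[b]$. Also $[a^2]=t_*[a^2]=-[a^2]$, so $[a^2]=0$. Hence $[b]$ generates $H_1(M(K))$, and
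\[
s_*[b]=[ubu^{-1}]=[a^{-1}b^{-1}a]=t_*(-[b])=[b].
\]

(2) Since $u$ is elliptic, $\Fix(s)$ is non-empty. Since $M(K)$ is a $\ZZ_2$-homology sphere, it is a circle by Smith theory.

(3) The group $N_s=\langle G_0,u\rangle$ has index $2$ in $N=\langle h,u,b\rangle$, and $h\notin N_s$. By the Reidemeister--Schreier method, $N_s$ is generated by $u$, $huh$, $b$ and $hbh=b^{-1}$. The fundamental group of the underlying space of $\HH^3/N_s$ is the quotient of $N_s$ by the subgroup generated by the elements that have fixed points in $\HH^3$ \cite{Armstrong}. Both $u$ and $huh$ have fixed points, so this quotient is cyclic. The space $\HH^3/N_s$ is the complement of an arc in $M(K)/s$, and hence $\pi_1(M(K)/s)$ is cyclic as well.
\end{proof}

\section{Crossing arcs and the homology of the double branched covering}
\label{sec:crossing}

In Sections \ref{sec:crossing}--\ref{sec:algebraic}, $D$ is a reduced prime alternating diagram of a non-trivial knot $K$.

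\begin{lemma}
\label{lem:omega}
(1) For every crossing $c$, we have $\omega(c)\ne0$.

(2) If $c\neq c'$ and $\omega(c)=\omega(c')$, then $c$ and $c'$ are twist equivalent.
\end{lemma}

\begin{proof}
Let $\Lambda$ be the lattice of integral $1$-chains of $\Gamma$, with the edges as an orthonormal basis. Let $Z$ be the sublattice of cycles, which is generated by the boundaries of the faces. Let $B$ be the sublattice of cuts, which is generated by the coboundaries of the vertices. Then $Z$ and $B$ are orthogonal. The order of $\Lambda/(Z\oplus B)$ is the number of spanning trees of $\Gamma$ (see \cite{BHN}). This is also the order of $H_1(M(K))$, because the Goeritz matrix of an alternating diagram is, up to sign, a reduced Laplacian matrix of $\Gamma$.

We construct an isomorphism $\Lambda/(Z\oplus B)\cong H_1(M(K))$ that sends each edge $c$ to $\omega(c)$. The map \eqref{eq:dihedral} sends the Wirtinger meridian of a segment $\sigma$ to an element $(y_\sigma,-1)$. The differences $y_\sigma-y_{\sigma'}$ generate $H_1(M(K))$. Given an oriented edge $e$ of $\Gamma$, draw the crossing so that $e$ points north, and name the four segments by their compass directions. Since $D$ is alternating, we can choose the colouring so that the overstrand always runs from SW to NE. The Wirtinger relations become
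\[
y_{NE}=y_{SW},\qquad y_{NW}+y_{SE}=2y_{NE}.
\]
Put $w(e)=y_{NE}-y_{NW}=y_{SW}-y_{NW}$. This element represents $\omega(e)$. The relations show that $w(e)$ changes sign when $e$ is reversed, so $w$ defines a homomorphism $\Lambda\to H_1(M(K))$. It is surjective because $D$ is connected.

If the edges at a vertex are oriented towards it, then the sum of the terms $y_{NE}-y_{NW}$ around that vertex telescopes to $0$. If the edges of a face are oriented so that the face lies to their west, then the sum of the terms $y_{SW}-y_{NW}$ around that face telescopes to $0$. Thus $w$ vanishes on $Z\oplus B$. By comparing orders, we see that its kernel is exactly $Z\oplus B$.

Since $\Gamma$ has no loops or bridges, every non-zero vector of $Z$ or $B$ has squared length at least $2$. So $Z\oplus B$ contains no vector of squared length $1$, which proves (1). If $\omega(c)=\omega(c')$, then one of the vectors $c\pm c'$ lies in $Z\oplus B$. It has squared length $2$, so it lies in $Z$ or in $B$. Accordingly, $c$ and $c'$ are parallel in $\Gamma$ or in $\Gamma^*$.
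\end{proof}

We next recall flypes. Suppose that $D$ consists of a crossing $c$ and two tangles, each of these three being joined to each of the other two by two strands. A \emph{flype} is a homeomorphism that fixes pointwise a ball containing one tangle, turns the other tangle over, and replaces $c$ with a crossing on the opposite side of the turned tangle. The new diagram is again reduced, prime and alternating. A homeomorphism is \emph{flat} if it preserves the projection sphere and carries one diagram to another, crossing arcs to crossing arcs. In both cases there is a natural bijection $c\mapsto c^f$ between the crossings of the two diagrams.

\begin{theorem}[Menasco and Thistlethwaite {\cite[Main Theorem]{MT}}]
\label{thm:flyping}
Let $K$ and $K'$ be knots given by reduced prime alternating diagrams. Then every orientation-preserving homeomorphism $(S^3,K)\to(S^3,K')$ is pairwise isotopic to a composition of flypes and flat homeomorphisms.
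\end{theorem}

\begin{lemma}
\label{lem:flype}
If $f$ is a flype or a flat homeomorphism, then $\omega(c^f)=f_*\omega(c)$ for every crossing $c$.
\end{lemma}

\begin{proof}
The map $f$ carries crossing arcs to crossing arcs, except at the crossing $c$ that is moved by a flype. In that case let $S$ be the boundary of the fixed ball, which meets the knot in four points. The crossing arc of $c$ can be slid to an arc in $S$ joining two of these points. The crossing arc of $c^f$ can be slid to a disjoint arc in $S$ joining the other two. These two arcs lift to parallel loops on the torus that covers $S$. Since $f$ fixes $S$ pointwise, the assertion follows.
\end{proof}

\section{Non-algebraic diagrams}
\label{sec:polyhedral}

This section is devoted to the following proposition.

\begin{proposition}
\label{prop:algebraic}
Suppose that $(S^3,K)$ admits a homeomorphism $f$ that preserves the orientation of $S^3$, reverses that of $K$, and satisfies $f_*=\pm1$ on $H_1(M(K))$. Then $D$ is algebraic.
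\end{proposition}

To prove it, we associate with a non-algebraic diagram a directed graph that is unaffected by flypes.

\begin{definition}
A partition $\Part$ of the crossings of $D$ into at least two parts is \emph{polyhedral} if $d(P)=4$ for each part $P$ and any two distinct parts are joined by at most one segment. It is \emph{irreducible} if, in addition, every union $X$ of parts with $d(X)=4$ is a part or the complement of a part. When $K$ is oriented, $Q(D,\Part)$ denotes the directed graph whose vertices are the parts and whose arrows are the segments joining distinct parts.
\end{definition}

In a polyhedral partition each part is joined to four others, so there are at least five parts.

\begin{lemma}
\label{lem:existence}
If $D$ is not algebraic, then it has an irreducible polyhedral partition.
\end{lemma}

\begin{proof}
Collapse bigons for as long as possible. The result is a $4$-valent plane graph with at least three vertices and no bigons, and it satisfies \eqref{eq:prime}. So it has no loops. If two vertices were joined by two edges, then by \eqref{eq:prime} their four remaining half-edges would all lie on one side of the circle formed by these edges, and the other side would be a bigon. Thus the graph is simple, and the inverse images of its vertices form a polyhedral partition.

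Now let $\Part$ be a polyhedral partition with the fewest parts, and suppose that it is not irreducible. Choose a minimal union $X$ of parts such that $d(X)=4$ and each of $X$ and $X^c$ contains at least two parts. Suppose that a part $P\subset X$ is joined to $X^c$ by $j\ge2$ segments. Then $d(X-P)=8-2j$, so $j=2$ and $d(X-P)=4$. By minimality, $X-P$ is a single part. It is joined to $P$ by two segments, which is impossible. Hence merging $X^c$ into one part gives a polyhedral partition with fewer parts, a contradiction.
\end{proof}

\begin{lemma}
\label{lem:partition}
An irreducible polyhedral partition $\Part$ has the following properties.
\begin{enumerate}
\item If $X$ is any set of crossings with $d(X)=4$, then $X$ or $X^c$ lies in a single part.
\item Twist equivalent crossings lie in the same part.
\item Let a flype or a flat homeomorphism carry $D$, $\Part$ and an orientation of $K$ to $D'$, $\Part'$ and an orientation of the image knot. Then the bijection $\Part\to\Part'$ is an isomorphism $Q(D,\Part)\cong Q(D',\Part')$. In particular, $\Part'$ is an irreducible polyhedral partition.
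\end{enumerate}
\end{lemma}

\begin{proof}
(1) We use induction on the number of parts that meet both $X$ and $X^c$. If there are none, the assertion is the irreducibility of $\Part$. Otherwise let $P$ be such a part. We may assume that neither $X$ nor $X^c$ lies in $P$. The standard inequality
\[
d(X-P)+d(P-X)\le d(X)+d(P)=8
\]
and \eqref{eq:prime} give $d(X-P)=4$. The complement of $X-P$ contains $P$ and meets another part. So, by induction, $X-P$ lies in a single part. The same holds for $X^c-P$. Then $\Part$ has at most three parts, a contradiction.

(2) If $c$ and $c'$ are twist equivalent, then there is a circle that passes through two regions and meets $D$ only at $c$ and $c'$. It divides the other crossings into two sets $X$ and $Y$. If one of them is empty, then $c$ and $c'$ are joined by two segments and so lie in the same part. Suppose that both are non-empty. Pushing the circle off $c$ and $c'$, we see that $d(X\cup\{c\})=d(X\cup\{c'\})=4$. By (1), one of $X\cup\{c\}$ and $Y\cup\{c'\}$ lies in a single part, and so does one of $X\cup\{c'\}$ and $Y\cup\{c\}$. If these two sets both contain $X$ or both contain $Y$, we are done. Otherwise all crossings but one lie in a single part, which is impossible.

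(3) This is clear for a flat homeomorphism. For a flype, let $c$ be the moving crossing, and let $X$ and $Y$ be the sets of crossings of the two tangles. We claim that $X\cup\{c\}$ or $Y\cup\{c\}$ lies in a single part. This is trivial if $X$ or $Y$ is empty. Otherwise $d(X)=d(Y)=4$. If the claim failed, then by (1) each of $X$ and $Y$ would lie in a single part, and $\Part$ would have at most three parts.

The flype moves each of the two tangles rigidly, so by symmetry we may assume that $X\cup\{c\}$ lies in a single part. Then every segment joining distinct parts has an end in $Y$. Under the flype, such a segment keeps its direction and its ends in $Y$, and an end in $X\cup\{c\}$ is replaced by an end in the image of $X\cup\{c\}$. So the arrows between the parts do not change. The last assertion holds because being polyhedral and irreducible are properties of the graph $Q$.
\end{proof}

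\begin{proof}[Proof of Proposition \ref{prop:algebraic}]
Suppose that $D$ is not algebraic. Orient $K$, and let $\Part$ be given by Lemma \ref{lem:existence}. By Theorem \ref{thm:flyping}, $f$ is pairwise isotopic to a composition of flypes and flat homeomorphisms. This composition induces a permutation $\varphi$ of the crossings of $D$. By Lemma \ref{lem:flype},
\[
\omega(\varphi(c))=f_*\omega(c)=\omega(c)
\]
for every crossing $c$. By Lemmas \ref{lem:omega}(2) and \ref{lem:partition}(2), $\varphi$ maps each part of $\Part$ to itself.

Since $f$ reverses $K$, Lemma \ref{lem:partition}(3) now shows that the identity map of $\Part$ is an isomorphism from $Q(D,\Part)$ to the same graph with all arrows reversed. So an arrow from $P$ to $P'$ is always accompanied by an arrow from $P'$ to $P$. This is impossible, because two parts are joined by at most one segment.
\end{proof}

\section{Algebraic diagrams}
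\label{sec:algebraic}

In this section, we prove the following proposition.

\begin{proposition}
\label{prop:Montesinos}
Suppose that $D$ is algebraic and that $M=M(K)$ admits an orientation-preserving involution $s$ with properties (1)--(3) of Proposition \ref{prop:involution}. Then $K$ satisfies condition (3) of Theorem \ref{main-theorem}.
\end{proposition}

We first recall the standard description of $D$ and $M$ (see \cite{Bonahon-Siebenmann, QH-Weber}). Collapsing a bigon is a series or parallel reduction of $\Gamma$, so $\Gamma$ is a series-parallel graph. Its decomposition along pairs of vertices \cite{Tutte} is therefore encoded by a tree $\Tree$, as follows.

Each vertex $v$ of $\Tree$ is labelled by a graph with at least three edges, which is either a cycle or a \emph{bond} (two vertices joined by parallel edges). Adjacent vertices have labels of different kinds. In the label of $v$, there are $n_v\ge0$ edges that belong to $\Gamma$, and the other edges correspond to the edges of $\Tree$ at $v$. We recover $\Gamma$ by gluing the labels along the latter edges and deleting them. Note that $n_v\ge2$ if $v$ is a leaf and $n_v\ge1$ if $v$ has valence $2$.

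In terms of $D$, this is the decomposition by Conway circles into twisted bands, the band of $v$ having $n_v$ crossings. Over the band of $v$, the manifold $M$ is a circle bundle over a planar surface. Its fibre is the lift of an arc running across the band, and so represents $\omega(c)$ for each crossing $c$ of $v$. These bundles are plumbed together along $\Tree$. Since $D$ is alternating, the Euler numbers are $n_v$ for cycles and $-n_v$ for bonds, up to an overall sign.

Because the signs alternate, the determinant of a linear subtree with weights $n_1,\dots,n_m$ is, up to sign, the number $q_m$ defined by
\[
q_0=1,\qquad q_1=n_1,\qquad q_i=n_iq_{i-1}+q_{i-2}.
\]
If all $n_i$ are positive, then $q_m\ge1$, and $q_m\ge2$ when $n_m\ge2$.

Call a vertex of valence at least $3$ a \emph{branch vertex}. If there is none, then $K$ is a $2$-bridge knot. So we assume that there is at least one. Then $M$ is a union of Seifert fibred \emph{pieces}, one for each branch vertex, with the following properties.
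\begin{enumerate}
\item[(a)] Each piece has a planar or spherical base. Its number of boundary components plus its number of singular fibres is the valence of the branch vertex.
\item[(b)] The singular fibres correspond bijectively to the leaves of $\Tree$. The singular fibre of a leaf represents $\omega(c)$ for each crossing $c$ of that leaf.
\item[(c)] The fibres of two adjacent pieces are not isotopic in their common torus.
\item[(d)] Each piece has at most one singular fibre of even multiplicity.
\end{enumerate}
Here (b) uses the inequality $q_m\geq 2$, and (c) uses $q_m\ge1$. For (d), note that two such fibres would give an epimorphism from the fundamental group of the piece onto $\ZZ_2$ that is trivial on the boundary. It would extend to $\pi_1(M)$, whereas $H_1(M)$ has odd order.

If there is exactly one branch vertex, then $K$ is a Montesinos knot. If there are more, then every piece has a hyperbolic base orbifold by (a) and (d), and the pieces form the JSJ decomposition of $M$ by (c). A piece with exactly one boundary torus is called an \emph{end piece}. It is fibred over a disc with at least two singular fibres.

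We use the following consequence of \cite[Theorems 2.2 and 8.6]{Meeks-Scott} and the uniqueness of the fibrations concerned.

\begin{theorem}[Meeks and Scott]
\label{thm:MS}
Let $W$ be a closed orientable irreducible $3$-manifold with finite first homology. Suppose that $W$ is Seifert fibred over $S^2$ with infinite fundamental group, or that all its JSJ pieces are Seifert fibred over hyperbolic orbifolds. Then, for any smooth involution of $W$, the JSJ tori and the fibrations of the pieces can be chosen in their homotopy classes so that they are preserved by the involution.
\end{theorem}

When $\pi_1(M)$ is infinite, we make this choice for $s$. It affects neither the multiplicities nor the homology classes of the singular fibres.

\begin{lemma}
\label{lem:half-turn}
Suppose that $\pi_1(M)$ is infinite. Let $X$ be an end piece, or let $X=M$ if there is only one piece. Then $s$ preserves $X$ and acts on it as the half-turn along the fibres.
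\end{lemma}

\begin{proof}
We first show that crossings $c$ and $c'$ in different leaves are not twist equivalent. By duality, we may assume that the leaf of $c$ is a bond. It contains a second crossing parallel to $c$, and every cut containing $c$ contains this crossing. So $c$ and $c'$ are not parallel in $\Gamma^*$. The neighbour of the leaf is a cycle, so the rest of $\Gamma$ is a series composition of at least two graphs between the ends of $c$. Hence no edge outside the leaf is parallel to $c$ in $\Gamma$.

By (b) and Lemma \ref{lem:omega}, the singular fibres of all the pieces represent non-zero classes that are pairwise distinct up to sign. None of these classes equals its negative, since $H_1(M)$ has odd order. As $s$ permutes the singular fibres and $s_*=1$, it maps each singular fibre to itself and preserves its orientation.

Thus $s$ preserves $X$, the orientation of its fibres, and hence the orientation of its base. The induced periodic map of the base fixes at least two interior points of a disc, or at least three points of a sphere. So it is the identity. Therefore $s$ rotates each fibre of $X$, and since $s$ has order $2$, it is the half-turn.
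\end{proof}

It follows that $X/s$ is Seifert fibred over the same surface as $X$, and that $s$ has no fixed points on regular fibres. On a singular fibre of odd multiplicity $\alpha$, the action is free and the image has multiplicity $\alpha$. A singular fibre of even multiplicity $\alpha$ is fixed pointwise, and its image has multiplicity $\alpha/2$.

\begin{proof}[Proof of Proposition \ref{prop:Montesinos}]
We use a bar to denote quotients by $s$. Recall that the orbifold fundamental group of a sphere with at least three cone points is not cyclic.

\smallskip
Case 1. There is exactly one branch vertex. Then $K$ is a Montesinos knot, and $M$ is fibred over $S^2(\alpha_1,\dots,\alpha_k)$ with $k\ge3$. If $\pi_1(M)$ is finite, then by (d) the multiplicities are $(2,3,3)$ or $(2,3,5)$, as required. Otherwise Lemma \ref{lem:half-turn} applies. Since $\pi_1(\bar M)$ is cyclic, $\bar M$ has at most two singular fibres. A singular fibre of $M$ becomes regular in $\bar M$ only if its multiplicity is $2$. By (d), it follows that $k=3$, that one multiplicity is $2$, and that the other two are odd.

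\smallskip
Case 2. There are at least two branch vertices. We derive a contradiction. There are at least two end pieces. The circle $\Fix(s)$ misses their boundaries by Lemma \ref{lem:half-turn}, so it meets at most one of them. Choose an end piece $X$ on which $s$ acts freely. Let $T=\partial X$, let $Y$ be the closure of $M-X$, and let $\phi\subset T$ be a regular fibre of $X$. We write $\Delta$ for the geometric intersection number on a torus and $Y(\phi)$ for the Dehn filling of $Y$ along $\phi$. We shall estimate the order of $H_1(Y(\phi))$ in two ways.

\smallskip
\emph{The quotient of $Y$.} The manifold $\bar X$ is fibred over a disc with at least two singular fibres, so $\bar T$ is incompressible in $\bar X$. Since $\pi_1(\bar M)$ is cyclic, some essential simple loop $\gamma\subset\bar T$ bounds a disc in $\bar Y$. Hence
\[
\bar Y\cong (D^2\times S^1)\,\#\,L,\qquad \bar M\cong \bar X(\gamma)\,\#\,L
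\]
for a closed $3$-manifold $L$.

The projection $H_1(M)\to H_1(\bar M)$ is injective, because its composition with the transfer is $1+s_*=2$. The singular fibres of $X$ are non-zero in $H_1(M)$, so $\bar X(\gamma)$ is not simply connected. As the free product $\pi_1(\bar X(\gamma))*\pi_1(L)$ is cyclic, we conclude that $\pi_1(L)=1$ and that $\pi_1(\bar X(\gamma))$ is cyclic.

Let $\bar\phi$ be the regular fibre of $\bar X$. If $\Delta(\gamma,\bar\phi)=0$, then $\pi_1(\bar X(\gamma))$ is a free product of at least two non-trivial cyclic groups. If $\Delta(\gamma,\bar\phi)\ge2$, then $\bar X(\gamma)$ has at least three singular fibres. Neither is possible, and so
\begin{equation}
\label{eq:quotient}
H_1(\bar Y)\cong\ZZ,\qquad \Delta(\gamma,\bar\phi)=1 .
\end{equation}

\smallskip
\emph{The upper bound.} Put $R=\ZZ[1/2]$ and consider the exact sequence
\[
0\to H_1(T;R)\to H_1(X;R)\oplus H_1(Y;R)\to H_1(M;R)\to0 .
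\]
The involution $s$ acts trivially on the two outer terms. Since $2$ is invertible in $R$, it acts trivially on the middle term. Hence $H_1(Y;R)\cong H_1(\bar Y;R)\cong R$ by the transfer. The same sequence with $\ZZ_2$ coefficients gives $H_1(Y;\ZZ_2)\cong\ZZ_2$. Therefore $H_1(Y)\cong\ZZ$. By duality, $H_1(T)\to H_1(Y)$ is onto. Its kernel is generated by a primitive class $\lambda$, and
\[
|H_1(Y(\phi))|=\Delta(\lambda,\phi),
\]
where an infinite group is given order $0$.

The double covering $p\colon T\to\bar T$ maps $H_1(T)$ isomorphically onto a subgroup of index $2$ and doubles intersection numbers. We have $p_*\phi=2\bar\phi$. Since $p_*\lambda$ vanishes in $H_1(\bar Y)$, we also have $p_*\lambda=m\gamma$ for some integer $m$. As $\lambda$ is primitive and $2\gamma$ lies in the image of $p_*$, the integer $m$ divides $2$. By \eqref{eq:quotient},
\[
2\Delta(\lambda,\phi)=\Delta(m\gamma,2\bar\phi)=2|m| .
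\]
Thus $H_1(Y(\phi))$ has order $1$ or $2$.

\smallskip
\emph{The lower bound.} Let $v$ be the branch vertex of $X$. By duality, we may assume that $v$ is a cycle. One component of $\Tree-v$ contains all the other branch vertices. Its crossings form a subgraph $\Gamma_Y$ of $\Gamma$, attached to the rest of $\Gamma$ at two vertices, and $Y$ is the double branched covering of the corresponding tangle.

The loop $\phi$ is the lift of an arc across the band of $v$. So $Y(\phi)$ is the double branched covering of the link obtained by closing this tangle with two arcs across the band, one in each of the two black regions at which $\Gamma_Y$ is attached. The resulting diagram is alternating and has Tait graph $\Gamma_Y$. Hence the order of $H_1(Y(\phi))$ is the number of spanning trees of $\Gamma_Y$.

The neighbours of $v$ are bonds, so $\Gamma_Y$ is a parallel composition of at least two graphs and is $2$-connected. It contains the crossings of at least two leaves, so it has at least four edges. It therefore either contains a cycle of length at least $3$ or is a bond with at least four edges. In both cases it has at least three spanning trees. This contradicts the upper bound, and Case 2 does not occur.
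\end{proof}

\begin{proof}[Proof of Theorem \ref{main-theorem}]
By Section \ref{sec:description}, it suffices to consider a hyperbolic alternating knot $K$ with a two-generator group. Let $D$ be a reduced prime alternating diagram of $K$. By Proposition \ref{prop:involution}, $K$ has a strong inversion that acts as $\pm1$ on $H_1(M(K))$. So $D$ is algebraic by Proposition \ref{prop:algebraic}. Propositions \ref{prop:involution} and \ref{prop:Montesinos} now show that $K$ satisfies condition (3).
\end{proof}

\section{Application to conjugate generating pairs}
\label{sec:application}

In this section $K$ is any hyperbolic knot, not necessarily alternating, and we use the notation of Section \ref{sec:inverting}. The point is that, by Lemma \ref{lem:inversion}, the axis of an inverting elliptic element never projects to a closed geodesic.

\begin{proof}[Proof of Theorem \ref{thm:Reid}]
Suppose that $G=\langle a,b\rangle$, where $b=gag^{-1}$ with $g\in G$, and that $a$ and $b$ are loxodromic. We have $\xi(a)=\xi(b)=\pm1$. After multiplying $g$ on the right by a power of $a$, we may assume that $\xi(g)=0$.

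Let $\ell_a$ and $\ell_b$ be the axes of $a$ and $b$, oriented in the direction of translation. Their four endpoints are distinct, so there is a $\pi$-rotation $f$ that interchanges these oriented geodesics. It commutes with the inverting elliptic element $h$, and so preserves the axis $\eta$ of $h$. Since $a$ and $b$ have the same complex translation length, $faf=b$ and $fbf=a$. Thus $f$ normalises $G$, and $\xi(fxf)=\xi(x)$ for all $x\in G$.

The isometry $r=g^{-1}f$ commutes with $a$, and $r\ne1$ because $G$ is torsion free. Its square $r^2=g^{-1}(fg^{-1}f)$ lies in $G$ and satisfies $\xi(r^2)=0$. The centraliser of $a$ in $G$ is infinite cyclic, and it is generated by $a$ because $\xi(a)=\pm1$. Hence $r^2=1$. An involution commuting with $a$ preserves the oriented geodesic $\ell_a$, so $r$ is the $\pi$-rotation about $\ell_a$. As $\ell_a$ meets $\eta$ orthogonally, $r$ preserves $\eta$.

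It follows that $g=fr^{-1}$ preserves $\eta$. Since $a\ne b$, we have $g\ne1$, so $g$ translates along $\eta$. Then $\eta$ projects to a closed geodesic contained in $\Fix(\bar h)-K$. This contradicts Lemma \ref{lem:inversion}.

Therefore $a$ and $b$ are parabolic. By Adams \cite[Theorem 4.3]{Adams}, $S^3-K$ is homeomorphic to the complement of a $2$-bridge knot, and so $K$ is a $2$-bridge knot \cite{Gordon-Luecke}. By Agol's classification \cite[Theorem 1.2(1)]{ALSS}, the only parabolic generating pairs of its group are the upper and lower meridian pairs, up to inversions and simultaneous conjugation.
\end{proof}

\end{document}
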